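\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\id}{{\rm id}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{A note on counting intermediate subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A reducible inclusion of factors with finite index may have infinitely many intermediate subfactors, but it has finitely many up to unitary conjugacy. We determine how large this number can be. If the index is $J$, it is at most $(\frac27+o(1))\,7^{\sqrt{J/7}}$. The bound is asymptotically attained, constant included, by hyperfinite subfactors of index $7m^2$. We also find the maximal growth when the intermediate algebras may have a center.
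\end{abstract}

\section{Introduction}

The intermediate subfactors of an inclusion $N\subset M$ play the role of the intermediate fields in Galois theory. For a crossed product by an outer action of a finite group, they correspond to the subgroups. A basic question is how many there can be, given the Jones index $J$.

Most of the work on this question concerns irreducible inclusions, those with $N'\cap M=\CC$. Watatani \cite{Wa} showed that the number is then finite. Longo \cite{L03} obtained the bound $(J^2)^{J^2}$, which Bakshi, Das, Liu and Ren \cite{BDLR} lowered to $9^J$. The bound $2^{J-1}$ is now available, see \cite{AGP,HJLW}. A further estimate, in terms of the dimension of the higher relative commutant $N'\cap M_1$, is given in \cite{IA}.

Irreducibility is however lost under the simplest operations, such as composing two inclusions. The unitaries of $N'\cap M$ can then move an intermediate subfactor in a continuous family, and Khoshkam and Mashood \cite{KM} determined when the set of intermediate subfactors remains finite. The natural quantity in general is the number $\nu(N\subset M)$ of orbits under these unitaries. Finiteness and an explicit bound for such conjugacy classes were recently obtained by Azzouz, Ghosh and Palcoux \cite{AGP}, from a rigidity theorem for separable algebras. To our knowledge, all the general estimates so far are at least exponential in $J$ or in $\dim (N'\cap M_1)$, and the true order of growth was not known.

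Here we solve this extremal problem. Our main result is
\begin{equation}\label{intro}
\limsup_{J\to\infty}\ 7^{-\sqrt{J/7}}\max_{[M:N]\le J}\nu(N\subset M)=\frac27\,,
\end{equation}
with no assumption on the type, the depth or the relative commutant. The maximum is of order $7^{\sqrt{J/7}}$ for all large $J$. We also show that exponential growth requires a large relative commutant: if $N'\cap M$ has rank $r$, then $\nu\le J^{O(r+\log J)}$.

The number seven has a simple explanation. An intermediate subfactor $P$ factorizes the inclusion map as $\iota=\beta\alpha$, and the dimensions of $\alpha$ and $\beta$ multiply to $\sqrt J$. Suppose that $\alpha:N\to P$ is given and has index $q$. We can rebuild $\beta$ from its restriction $\iota$ one irreducible summand at a time. Each step offers at most $q$ choices and uses up at least $\sqrt q$ of the dimension of $\iota$. This suggests the count $q^{\sqrt{J/q}}$, and the best integer is $q=7$, narrowly ahead of $q=8$.

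The harder point is that the number of possible $\alpha$ is negligible. Already for a twisted crossed product this number involves second cohomology. Izumi and Kosaki \cite{IK} proved finiteness of the corresponding cohomology for subfactors, but we need an estimate that is subexponential in the index. We associate to each irreducible extension of $N$ a sequence of vectors $\Psi_g$, in spaces that do not depend on the extension. Vectors of different extensions become orthogonal as $g\to\infty$. On the other hand, a single contraction takes $\Psi_g$ to $\Psi_{g+1}$ for all extensions at once, with an exponentially small error. So the extensions are already separated when $g$ is logarithmic in the index.

The construction uses the regular half-braiding of Neshveyev and Yamashita \cite{NY}, see also \cite{PSV}. The vectors $\Psi_g$ are a variant of the states that a Frobenius algebra defines on a surface of genus $g$ in topological field theory, cf.\ \cite{FRS}, and their scalar products obey a formula of Frobenius--Mednykh type. For finite groups, stabilization in large genus was studied by Dunfield and Thurston \cite{DT}. No topology is needed below.

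\section{Factorizations of a morphism}

All von Neumann algebras have separable predual. Let $N\subset M$ be an inclusion of factors with a normal faithful conditional expectation of finite index \cite{Jo,Ko}. We denote by $J$ the minimal index, the least index of such an expectation. Our upper bounds increase with $J$, so they also hold for the Jones index. The algebra $N'\cap M$ is finite dimensional, and $r$ denotes the dimension of its maximal abelian $*$-subalgebras.

Two intermediate von Neumann algebras $P,P'$ are \emph{conjugate} if $P'=uPu^*$ for a unitary $u\in N'\cap M$. We write $\nu(N\subset M)$ for the number of conjugacy classes of intermediate factors.

Tensoring with a type III factor changes neither the minimal index nor the relative commutant, and it keeps non-conjugate subalgebras non-conjugate. So for upper bounds we may assume that all the factors involved are of type III. If $P$ is an intermediate factor, both $N\subset P$ and $P\subset M$ have finite index. This follows by restricting the Pimsner--Popa inequality \cite{PP,L90}, first for $N\subset M$ and then for $M'\subset N'$.

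We recall the calculus of sectors \cite{L90,LR,BKLR}. A \emph{morphism} $\rho:A\to B$ is a unital normal $*$-homomorphism of type III factors whose image has finite index. We set
\[
\Hom(\rho,\sigma)=\{t\in B: t\rho(x)=\sigma(x)t,\ x\in A\}\,,
\]
and $s\otimes t=s\rho(t)$ if $s$ has source $\rho$. We write $\rho\cong\sigma$ for unitary equivalence, and $\rho\prec\sigma$ if $\rho$ is equivalent to a direct summand of $\sigma$. Every morphism is a finite direct sum of irreducible ones, uniquely up to equivalence.

The dimension $d(\rho)$ is the square root of the minimal index. It is additive and multiplicative. We have $d(\rho)=1$ if $\rho$ is an isomorphism, and $d(\rho)\ge\sqrt2$ otherwise \cite{Jo}. In particular $\dim\Hom(\rho,\sigma)\le d(\rho)d(\sigma)$.

Each $\rho$ has a conjugate $\bar\rho$, with a standard solution $R_\rho\in\Hom(\id,\bar\rho\rho)$, $\bar R_\rho\in\Hom(\id,\rho\bar\rho)$ of the conjugate equations
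\begin{equation}\label{conj}
(\bar R_\rho^*\otimes1_\rho)(1_\rho\otimes R_\rho)=1_\rho\,,\qquad (R_\rho^*\otimes1_{\bar\rho})(1_{\bar\rho}\otimes\bar R_\rho)=1_{\bar\rho}\,.
\end{equation}
The formula $\Tr f=R_\rho^*(1\otimes f)R_\rho=\bar R_\rho^*(f\otimes1)\bar R_\rho$ defines a trace with $\Tr1_\rho=d(\rho)$. Intertwiner spaces carry the scalar product $\langle f,h\rangle=\Tr(f^*h)$, and $\|\cdot\|$ is the associated norm. The Frobenius reciprocity maps, which move a factor from source to target by means of $R$ or $\bar R$, are unitary. The partial traces $\Tr^l_\rho$ and $\Tr^r_\rho$ are the adjoints of $h\mapsto1_\rho\otimes h$ and $h\mapsto h\otimes1_\rho$. Thus
\[
\Tr_\rho^lf=(R_\rho^*\otimes1)(1_{\bar\rho}\otimes f)(R_\rho\otimes1)\,,\qquad \|\Tr_\rho^lf\|^2\le d(\rho)\|f\|^2\,.
\]

We call a morphism $\alpha:N\to P$ an \emph{extension} of $N$. Two extensions $\alpha,\alpha'$ are \emph{isomorphic} if $\theta\alpha\cong\alpha'$ for an isomorphism $\theta:P\to P'$. A \emph{factorization} of a morphism $\iota:N\to M$ is a pair $\alpha:N\to P$, $\beta:P\to M$ with $\beta\alpha\cong\iota$. Two factorizations are isomorphic if there is an isomorphism $\theta:P\to P'$ with $\theta\alpha\cong\alpha'$ and $\beta'\theta\cong\beta$.

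\begin{lemma}\label{fact}
Let $\iota:N\to M$ be the inclusion map. If the factorizations of $\iota$ given by two intermediate factors $P,P'$ are isomorphic, then $P$ and $P'$ are conjugate.
\end{lemma}
\begin{proof}
Composing $\theta$ with an inner automorphism of $P'$, we may assume that $\theta$ is the identity on $N$. As $\beta'\theta\cong\beta$, we have $\theta=\Ad u|_P$ for a unitary $u\in M$. Then $u\in N'\cap M$ and $uPu^*=P'$.
\end{proof}

Note that $d(\iota)=\sqrt J$ and that $\iota$ has $r$ irreducible summands, counted with multiplicity. The same holds for $\bar\iota$, and $(\alpha,\beta)\mapsto(\bar\beta,\bar\alpha)$ is a bijection between the classes of factorizations of $\iota$ and those of $\bar\iota$.

\section{A bound for the number of lifts}

Fix an extension $\alpha:N\to P$, not necessarily irreducible, and put $k=d(\alpha)$. For a morphism $\sigma:N\to M$, let $\ell_\alpha(\sigma)$ be the number of equivalence classes of $\beta:P\to M$ with $\beta\alpha\cong\sigma$. We allow the empty direct sum, with $\ell_\alpha(0)=1$.

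For an irreducible $\rho:N\to M$, let $O(\rho)$ be the set of classes of irreducible $\eta:P\to M$ with $\rho\prec\eta\alpha$. If $\rho\prec\sigma\cong\beta\alpha$, some summand of $\beta$ belongs to $O(\rho)$. Therefore
\begin{equation}\label{rec}
\ell_\alpha(\sigma)\le\sum_{\eta\in O(\rho),\ \eta\alpha\prec\sigma}\ell_\alpha(\sigma\ominus\eta\alpha)\,,\qquad\rho\prec\sigma\,.
\end{equation}

\begin{lemma}\label{options}
We have $|O(\rho)|\le k^2$. Hence $\ell_\alpha(\sigma)\le k^{2r}$ if $\sigma$ has $r$ irreducible summands.
\end{lemma}
\begin{proof}
Each $\eta\in O(\rho)$ satisfies $d(\eta)\ge d(\rho)/k$. By Frobenius reciprocity it is a summand of $\rho\bar\alpha$, which has dimension $kd(\rho)$. The second statement follows from \eqref{rec} by induction.
\end{proof}

Put $\gamma_q=q^{1/\sqrt q}$. The function $\log q/\sqrt q$ increases up to $e^2$ and then decreases. Since
\[
\log\gamma_6=0.7314\ldots\,,\qquad\log\gamma_7=0.7354\ldots\,,\qquad\log\gamma_8=0.7351\ldots\,,
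\]
we have $\gamma_q\le\gamma_8<\gamma_7$ for every positive integer $q\ne7$.

We say that $\alpha$ is \emph{exceptional} if it is irreducible and $\alpha\bar\alpha$ is a direct sum of seven automorphisms. By Frobenius reciprocity these are the classes of automorphisms $\theta$ with $\theta\alpha\cong\alpha$, each occurring once. They form a group $G_\alpha\simeq\ZZ_7$. We say that $\rho$ is \emph{special} for $\alpha$ if $\alpha$ is exceptional and $\rho$ is isomorphic to $\alpha$ as an extension of $N$.

\begin{lemma}\label{kraft}
If the irreducible morphism $\rho$ is not special for $\alpha$, then
\[
\sum_{\eta\in O(\rho)}\gamma_8^{-kd(\eta)}\le1\,.
\]
\end{lemma}
\begin{proof}
Let $q=|O(\rho)|\le k^2$. The sum is at most $q\gamma_8^{-k}\le q\gamma_8^{-\sqrt q}$. So the claim holds if $q\ne7$, and also if $q=7$ and $k^2\ge8$.

Let then $q=7$ and $7\le k^2<8$. If some $\eta\in O(\rho)$ is not an isomorphism, the sum is at most
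\[
6\gamma_8^{-\sqrt7}+\gamma_8^{-\sqrt{14}}<0.93\,.
\]
Suppose finally that $O(\rho)$ consists of seven isomorphisms $\eta_i$. They are summands of $\rho\bar\alpha$, so $d(\rho)\ge7/k$ and
\[
d(\eta_i\alpha)-d(\rho)\le k-7/k<1\,.
\]
Thus $\eta_i\alpha\cong\rho$ for all $i$, and $\alpha$ is irreducible. The seven automorphisms $\eta_1^{-1}\eta_i$ are inequivalent summands of $\alpha\bar\alpha$. Their complement has dimension $k^2-7<1$, so it is zero. Hence $\rho$ is special, contrary to the assumption.
\end{proof}

Let $d_\alpha(\sigma)$ be the total dimension of the irreducible summands of $\sigma$ that are special for $\alpha$. It vanishes unless $\alpha$ is exceptional.

\begin{proposition}\label{lifts}
We have
\[
\ell_\alpha(\sigma)\le\gamma_7^{\,d_\alpha(\sigma)}\gamma_8^{\,d(\sigma)-d_\alpha(\sigma)}\,.
\]
If $\alpha$ is exceptional, there are at most $\frac17\ell_\alpha(\sigma)+1$ classes of factorizations of $\sigma$ whose first term is isomorphic to $\alpha$.
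\end{proposition}
\begin{proof}
Denote the right hand side by $w(\sigma)$. It is multiplicative over direct sums. By \eqref{rec} and induction, it suffices to show that
\[
\sum_{\eta\in O(\rho)}w(\eta\alpha)^{-1}\le1
\]
for every irreducible $\rho$. If $\rho$ is not special, this follows from Lemma \ref{kraft}, because $w(\eta\alpha)\ge\gamma_8^{kd(\eta)}$. If $\rho\cong\eta_1\alpha$ is special, then $O(\rho)=\eta_1G_\alpha$ has seven elements, each with $w(\eta\alpha)=w(\rho)=7$.

For the second statement, $G_\alpha$ acts on the classes of lifts by $\beta\mapsto\beta\theta$, and lifts in the same orbit give isomorphic factorizations. A fixed point satisfies $\beta^{\oplus7}\cong\beta\alpha\bar\alpha\cong\sigma\bar\alpha$, so there is at most one. All other orbits have seven elements.
\end{proof}

\section{Half-braidings}\label{hb}

We now turn to the number of extensions. Fix a morphism $\Theta:N\to N$ and put $n=d(\Theta)$. For a type III factor $A$, let $\Irr(A)$ be a set of representatives of the irreducible morphisms $N\to A$, with $\id\in\Irr(N)$. Let $S\subset\Irr(N)$ be the set of irreducible summands of $\Theta$, and put
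\[
\tau=\bigoplus_{\lambda\in S}\lambda\,,\qquad I_A=\bigoplus_{x\in\Irr(A)}x\tau\bar x\,.
\]
The second sum is formal. An intertwiner between formal sums is a matrix of intertwiners with finitely many nonzero entries in each row and column, so no question of convergence will arise. We drop the subscript of $I_A$ when it is clear.

Let $y:A\to B$ be a morphism, $x\in\Irr(A)$ and $x'\in\Irr(B)$. For $w\in\Hom(x',yx)$ put
\[
w^\vee=(1_{\bar x'y}\otimes\bar R_x^*)(1_{\bar x'}\otimes w\otimes1_{\bar x})(R_{x'}\otimes1_{\bar x})\in\Hom(\bar x,\bar x'y)\,.
\]
Define $c_y\in\Hom(yI_A,I_By)$ as the matrix whose entry from $yx\tau\bar x$ to $x'\tau\bar x'y$ is
\begin{equation}\label{cdef}
\sqrt{d(x)d(x')}\ \sum_ww^*\otimes1_\tau\otimes w^\vee\,,
\end{equation}
where $w$ runs over an orthonormal basis. For a formal sum $y$, we take the direct sum over its summands. The next lemma is the construction of \cite{NY}, written for morphisms between different factors.

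\begin{lemma}\label{half}
Each $c_y$ is unitary and $c_\id=1$. Moreover
\begin{equation}\label{nat}
c_{y'}(f\otimes1_I)=(1_I\otimes f)c_y\,,\quad f\in\Hom(y,y')\,,\qquad c_{yz}=(c_y\otimes1_z)(1_y\otimes c_z)\,.
\end{equation}
\end{lemma}
\begin{proof}
For fixed $x$, the isometries $\sqrt{d(x')}\,w$ decompose $yx$. For fixed $x'$, the isometries $\sqrt{d(x)}\,w^\vee$ decompose $\bar x'y$, since $w\mapsto w^\vee$ is unitary. So $c_y$ is the product of two unitaries, which identify $yI_A$ and $I_By$ with $\bigoplus_{x,x',w}x'\tau\bar x$.

The first relation in \eqref{nat} follows from $((f\otimes1)w)^\vee=(1\otimes f)w^\vee$. For the second, let $w_1$ and $w_2$ run over orthonormal bases of $\Hom(x'',yx')$ and $\Hom(x',zx)$, and let $x'$ vary. The elements $\sqrt{d(x')}\,(1_y\otimes w_2)w_1$ form an orthonormal basis of $\Hom(x'',yzx)$. By \eqref{conj},
\[
((1_y\otimes w_2)w_1)^\vee=(w_1^\vee\otimes1_z)w_2^\vee\,,
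\]
and we insert this basis in \eqref{cdef}. Taking $y=z=\id$ gives $c_\id=1$.
\end{proof}

Let $\alpha\in\Irr(P)$ satisfy $\bar\alpha\alpha\prec\Theta$, and put $k=d(\alpha)$, so that $k^2\le n$. For $y:N\to N$ set $V_\alpha(y)=\Hom(\alpha,\alpha y)$. These spaces have the associative product
\[
t_1\cdot t_2=(t_1\otimes1_{y_2})t_2\in V_\alpha(y_1y_2)\,,\qquad t_i\in V_\alpha(y_i)\,.
\]
For $t\in V_\alpha(y)$ we put $\check t=(R_\alpha^*\otimes1_y)(1_{\bar\alpha}\otimes t)\in\Hom(\bar\alpha\alpha,y)$. Then
\begin{equation}\label{ptr}
\Tr_\alpha^l(t_1t_2^*)=\check t_1\check t_2^{\,*}\,.
\end{equation}

Choose an orthogonal basis $\T_\alpha$ of $V_\alpha(\tau)$ made of isometries, each $t\in\T_\alpha$ lying in $V_\alpha(\lambda_t)$ for some $\lambda_t\in S$. Put $a_t=\sqrt{d(\lambda_t)}/k$. By Frobenius reciprocity, the elements $\sqrt k\,a_t\check t^{\,*}$ are isometries in $\Hom(\lambda_t,\bar\alpha\alpha)$ that decompose $\bar\alpha\alpha$. In particular $\sum_ta_t^2=1$. We also define
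\[
j(t)=k^{-1/2}(t\otimes1_{\bar\alpha})\bar R_\alpha\in\Hom(\id,\alpha\tau\bar\alpha)\subset\Hom(\id,I_P)\,,
\]
\[
\tilde\jmath(t)=c_\alpha^*(j(t)\otimes1_\alpha)\in V_\alpha(I_N)\,.
\]
The $j(t)$, $t\in\T_\alpha$, are an orthonormal basis of $\Hom(\id,\alpha\tau\bar\alpha)$.

Let now $\alpha'\in\Irr(P')$ be a second such extension, with $k'=d(\alpha')$. The map
\[
F(f)=(1_{\alpha'\bar\alpha}\otimes\bar R_\alpha^*)(1_{\alpha'}\otimes f\otimes1_{\bar\alpha})(\bar R_{\alpha'}\otimes1_{\alpha'\bar\alpha})
\]
is a unitary from $\Hom(\bar\alpha'\alpha',\bar\alpha\alpha)$ onto $\End(\alpha'\bar\alpha)$. For $s\in V_{\alpha'}(y)$ and $t\in V_\alpha(y)$ we set
\[
\Pi(s,t)=F(\check t^{\,*}\check s)\in\End(\alpha'\bar\alpha)\,.
\]
For irreducible $z:P\to P'$, let $p_z$ be the projection onto the $z$-isotypic part of $\alpha'\bar\alpha$, possibly zero. For $w\in\Hom(\alpha',z\alpha)$, put
\[
\widehat w=(1_z\otimes\bar R_\alpha^*)(w\otimes1_{\bar\alpha})\in\Hom(\alpha'\bar\alpha,z)\,.
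\]
Cancelling the pairs of $R$ and $\bar R$ by \eqref{conj}, we get
\begin{equation}\label{rep}
\widehat w\,\Pi(s,t)=\big[(1_z\otimes t^*)(w\otimes1_y)s\big]^{\wedge}\,.
\end{equation}
This relation, for all $z$ and $w$, determines $\Pi(s,t)$.

\begin{lemma}\label{fourier}
\begin{itemize}
\item[a)] $\Pi(s_1\cdot s_2,t_1\cdot t_2)=\Pi(s_1,t_1)\Pi(s_2,t_2)$.
\item[b)] The elements $\sqrt{a_sa_t}\,\Pi(s,t)$, with $s\in\T_{\alpha'}$, $t\in\T_\alpha$ and $\lambda_s=\lambda_t$, form an orthonormal basis of $\End(\alpha'\bar\alpha)$. If $\lambda_s\ne\lambda_t$, then $\Pi(s,t)=0$.
\item[c)] If $\alpha'=\alpha$, then $\sum_ta_t^2\,\Pi(t,t)=p_\id$.
\end{itemize}
\end{lemma}
\begin{proof}
Part a) follows by applying \eqref{rep} twice. If $\lambda_s=\lambda_t=\lambda$, then
\[
\|\check t^{\,*}\check s\|^2=kk'/d(\lambda)=(a_sa_t)^{-1}\,.
\]
These elements are the matrix units for the above decompositions of $\bar\alpha'\alpha'$ and $\bar\alpha\alpha$, up to normalization. As $F$ is unitary, b) follows. Finally $\sum_ta_t^2\,\check t^{\,*}\check t=k^{-1}1$ and $F(1)=\bar R_\alpha\bar R_\alpha^*=kp_\id$, which gives c).
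\end{proof}

For irreducible $z:P\to P'$, $s\in\T_{\alpha'}$ and $t\in\T_\alpha$, define the number $\mu_z(s,t)$ by
\begin{equation}\label{mu}
(j(s)^*\otimes1_z)\,c_z\,(1_z\otimes j(t))=\mu_z(s,t)\,1_z\,.
\end{equation}

\begin{lemma}\label{mulemma}
We have
\begin{equation}\label{central}
\Pi(\tilde\jmath(s),\tilde\jmath(t))=\sum_z\overline{\mu_z(s,t)}\,p_z\,,\qquad\sum_{s,t}a_sa_t\,\mu_z(s,t)\,\Pi(s,t)=\frac{p_z}{d(z)^2}\,.
\end{equation}
If $\alpha'=\alpha$ and $z\not\cong\id$, then
\begin{equation}\label{kill}
\sum_ta_t^2\,\mu_z(t,t)=0\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $w\in\Hom(\alpha',z\alpha)$. By \eqref{nat},
\[
(w\otimes1_I)c_{\alpha'}^*=(1_z\otimes c_\alpha^*)(c_z^*\otimes1_\alpha)(1_I\otimes w)\,.
\]
Therefore
\[
(1_z\otimes\tilde\jmath(t)^*)(w\otimes1_I)\tilde\jmath(s)=\big((1_z\otimes j(t)^*)c_z^*(j(s)\otimes1_z)\otimes1_\alpha\big)w=\overline{\mu_z(s,t)}\,w\,,
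\]
and the first identity follows from \eqref{rep}.

Only the entry $x=\alpha$, $x'=\alpha'$ of $c_z$ contributes to \eqref{mu}. So the left hand side of \eqref{mu} equals
\[
\sum_w(\bar R_{\alpha'}^*\otimes1_z)\big(s^*(w^*\otimes1_\tau)(1_z\otimes t)\otimes w^\vee\big)(1_z\otimes\bar R_\alpha)=\sum_w\widehat w\,\Pi(s,t)^*\,\widehat w^{\,*}\,.
\]
Here we used $(\bar R_{\alpha'}^*\otimes1_z)(1_{\alpha'}\otimes w^\vee)=\widehat w$ and \eqref{rep}. The $\widehat w$ are an orthonormal basis, so $\sum_w\widehat w^{\,*}\widehat w=p_z/d(z)$. Taking the trace,
\[
\mu_z(s,t)=d(z)^{-2}\langle\Pi(s,t),p_z\rangle\,.
\]
The second identity is now the expansion of $p_z$ in the basis of Lemma \ref{fourier} b), and \eqref{kill} follows from Lemma \ref{fourier} c).
\end{proof}

\section{A bound for irreducible extensions}

We keep the notation of Section \ref{hb}. For $g\ge1$ and $\mathbf t=(t_1,\dots,t_g)\in\T_\alpha^g$, put
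\[
a_{\mathbf t}=a_{t_1}\cdots a_{t_g}\,,\qquad X_{\mathbf t}=t_1\cdot\ldots\cdot t_g\,,\qquad Y_{\mathbf t}=\tilde\jmath(t_g)\cdot\ldots\cdot\tilde\jmath(t_1)\,.
\]
The $X_{\mathbf t}$ are isometries with orthogonal ranges. We define
\[
u_g=\sum_{\mathbf t}a_{\mathbf t}\,Y_{\mathbf t}X_{\mathbf t}^*\in\Hom(\alpha\tau^g,\alpha I_N^g)\,,\qquad\Psi_g^\alpha=\Tr_\alpha^lu_g\,.
\]

By \eqref{cdef}, $\tilde\jmath(t)$ has a component at $x\in\Irr(N)$ only if $\alpha\prec\alpha x$, which implies $x\in S$. Hence
\[
\Psi_g^\alpha\in\HH_g:=\Hom(\tau^g,K^g)\,,\qquad K=\bigoplus_{x\in S}x\tau\bar x\,.
\]
The Hilbert space $\HH_g$ does not depend on $\alpha$. Since $d(\tau)\le n$ and $d(K)\le n^3$, we have
\begin{equation}\label{dim}
\dim\HH_g\le n^{4g}\,.
\end{equation}

\begin{proposition}\label{overlap}
Let $m_z$ be the multiplicity of $z$ in $\alpha'\bar\alpha$. Then
\[
\langle\Psi_g^\alpha,\Psi_g^{\alpha'}\rangle=\sum_zm_z\,d(z)^{1-2g}\,.
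\]
In particular $\|\Psi_g^\alpha\|\ge1$. If $\alpha$ and $\alpha'$ are not isomorphic, then $\langle\Psi_g^\alpha,\Psi_g^{\alpha'}\rangle\to0$ as $g\to\infty$.
\end{proposition}
\begin{proof}
By \eqref{ptr}, the trace property and the unitarity of $F$,
\[
\langle\Psi_g^\alpha,\Psi_g^{\alpha'}\rangle=\sum_{\mathbf s,\mathbf t}a_{\mathbf s}a_{\mathbf t}\Tr(\check X_{\mathbf s}^*\check X_{\mathbf t}\check Y_{\mathbf t}^*\check Y_{\mathbf s})=\sum_{\mathbf s,\mathbf t}a_{\mathbf s}a_{\mathbf t}\big\langle\Pi(X_{\mathbf s},X_{\mathbf t}),\Pi(Y_{\mathbf s},Y_{\mathbf t})\big\rangle\,.
\]
By Lemma \ref{fourier} a) and \eqref{central}, this equals
\[
\sum_z\Big\langle\Big(\sum_{s,t}a_sa_t\,\mu_z(s,t)\,\Pi(s,t)\Big)^g,\,p_z\Big\rangle=\sum_zd(z)^{-2g}\Tr p_z\,,
\]
which is the stated formula. For $\alpha'=\alpha$, the summand $z=\id$ contributes $1$. If an isomorphism $z$ occurs in $\alpha'\bar\alpha$, then $\alpha'\prec z\alpha$, so $\alpha'\cong z\alpha$ by irreducibility. Otherwise $d(z)>1$ for all the summands.
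\end{proof}

We next construct an operator that raises $g$. For any $A$, consider
\[
\Lambda=\tfrac12(c_{I}+c_{I}^*)\in\End(I_A^2)\,,\qquad L_g=(\Lambda\otimes1_{I^{g-1}})\cdots(1_{I^{g-1}}\otimes\Lambda)\in\End(I_A^{g+1})\,.
\]
So $L_g$ moves the last factor to the first place, averaging at each step over the two available half-braidings. Let $b=\bigoplus_\lambda\sqrt{d(\lambda)}\,1_\lambda\in\End(\tau)$. We regard $b$ as an element of $\Hom(\tau,I_N)$ through the summand $x=\id$. Let $T_g:\HH_g\to\HH_{g+1}$ be the map
\[
f\mapsto L_g(f\otimes b)\,,
\]
followed by the orthogonal projection onto $\HH_{g+1}$. It does not depend on $\alpha$.

\begin{proposition}\label{shift}
For every $\alpha$,
\[
T_g^*\Psi_{g+1}^\alpha=\Psi_g^\alpha\,,\qquad\|T_g\Psi_g^\alpha-\Psi_{g+1}^\alpha\|^2\le2^{-g}n^3\,.
\]
\end{proposition}
\begin{proof}
We first transport everything from $N$ to $P$. Let
\[
C_g=(1_{I^{g-1}}\otimes c_\alpha)\cdots(c_\alpha\otimes1_{I^{g-1}})\,,
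\]
a unitary in $\Hom(\alpha I_N^g,I_P^g\alpha)$. Applying \eqref{nat} to the intertwiner $f=c_\alpha$ gives $C_2(1_\alpha\otimes c_{I_N})=(c_{I_P}\otimes1_\alpha)C_2$. The same relation then holds for the adjoints, so
\begin{equation}\label{yb}
C_{g+1}(1_\alpha\otimes L_g)=(L_g\otimes1_\alpha)C_{g+1}\,.
\end{equation}
By the definition of $\tilde\jmath$,
\begin{equation}\label{uP}
C_gu_g=\sum_{\mathbf t}a_{\mathbf t}(j_{\mathbf t}\otimes1_\alpha)X_{\mathbf t}^*\,,\qquad j_{\mathbf t}=j(t_g)\otimes\cdots\otimes j(t_1)\,.
\end{equation}
Put $b'=c_\alpha(1_\alpha\otimes b)$. By \eqref{cdef}, $b'=k^{-1/2}\,1_\alpha\otimes b\otimes R_\alpha$, an element of $\Hom(\alpha\tau,\alpha\tau\bar\alpha\alpha)$. Hence
\begin{equation}\label{bprime}
(j(t)^*\otimes1_\alpha)b'=a_tt^*\,,\qquad\|b'\|^2=k\sum_{\lambda\in S}d(\lambda)^2\le kn^2\,.
\end{equation}

Let $z:P\to P$ be irreducible and $v\in\Hom(z,I_P)$. By \eqref{nat},
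\[
c_I(j(t)\otimes v)=v\otimes j(t)\,,\qquad c_I^*(j(t)\otimes v)=(v\otimes1_I)c_z^*(j(t)\otimes1_z)\,.
\]
Therefore
\begin{equation}\label{step}
\Lambda(j(t)\otimes v)=(v\otimes1_I)\Lambda_z(t)\,,\qquad\Lambda_z(t)=\tfrac12\big(1_z\otimes j(t)+c_z^*(j(t)\otimes1_z)\big)\,.
\end{equation}
We have $\Lambda_\id(t)=j(t)$ and, by \eqref{mu},
\begin{equation}\label{stepnorm}
\Lambda_z(t)^*\Lambda_z(t)=\tfrac12\big(1+{\rm Re}\,\mu_z(t,t)\big)1_z\,.
\end{equation}
Iterating \eqref{step},
\[
L_g(j_{\mathbf t}\otimes v)=(v\otimes1_{I^g})\Lambda_z(\mathbf t)\,,\qquad\Lambda_z(\mathbf t)=(\Lambda_z(t_g)\otimes1_{I^{g-1}})\cdots(\Lambda_z(t_2)\otimes1_I)\Lambda_z(t_1)\,.
\]

Now decompose $\alpha\tau\bar\alpha$ by isometries $v\in\Hom(z_v,\alpha\tau\bar\alpha)$ with $z_v$ irreducible. We take the $j(t)$ as the isometries for the identity summands. Put $b_v=(v^*\otimes1_\alpha)b'$. By \eqref{yb} and \eqref{uP},
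\[
C_{g+1}(1_\alpha\otimes L_g)(u_g\otimes b)=\sum_v\sum_{\mathbf t}a_{\mathbf t}\big((v\otimes1_{I^g})\Lambda_{z_v}(\mathbf t)\otimes1_\alpha\big)\,b_v\,(X_{\mathbf t}^*\otimes1_\tau)\,.
\]
By \eqref{bprime}, the terms with $z_v=\id$ add up exactly to $C_{g+1}u_{g+1}$. The other terms are mutually orthogonal, because both the $v$ and the $X_{\mathbf t}$ have orthogonal ranges. By \eqref{stepnorm} and \eqref{kill}, the squared norm of their sum is
\[
\sum_{v:\,z_v\not\cong\id}\|b_v\|^2\Big(\sum_ta_t^2\,\frac{1+{\rm Re}\,\mu_{z_v}(t,t)}2\Big)^g\le2^{-g}\|b'\|^2\le2^{-g}kn^2\,.
\]
Applying $C_{g+1}^*$ and then $\Tr_\alpha^l$, we obtain
\[
\|L_g(\Psi_g^\alpha\otimes b)-\Psi_{g+1}^\alpha\|^2\le2^{-g}k^2n^2\le2^{-g}n^3\,.
\]
Projecting onto $\HH_{g+1}$ gives the inequality.

For the adjoint, $T_g^*h$ is the projection onto $\HH_g$ of $\Tr_\tau^r((1_{I^g}\otimes b^*)L_g^*h)$. The operator $\Lambda$ is selfadjoint and $\Lambda(j(t)\otimes j(t'))=j(t')\otimes j(t)$. So $L_g^*(j(t)\otimes j_{\mathbf t})=j_{\mathbf t}\otimes j(t)$. By \eqref{yb}, \eqref{uP} and \eqref{bprime},
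\begin{align*}
C_g\Tr_\tau^r\big((1_{\alpha I^g}\otimes b^*)(1_\alpha\otimes L_g^*)u_{g+1}\big)&=\Tr_\tau^r\big((1_{I^g}\otimes b'^*)(L_g^*\otimes1_\alpha)C_{g+1}u_{g+1}\big)\\
&=\sum_{\mathbf t}a_{\mathbf t}(j_{\mathbf t}\otimes1_\alpha)\Big(\sum_ta_t^2\Tr_\tau^r(tt^*)\Big)X_{\mathbf t}^*\,.
\end{align*}
The element $\Tr_\tau^r(tt^*)\in\End(\alpha)=\CC1_\alpha$ has trace $k$, so it equals $1_\alpha$. As $\sum_ta_t^2=1$, the right hand side is $C_gu_g$. We cancel $C_g$ and apply $\Tr_\alpha^l$.
\end{proof}

The operators $T_g$ need not be contractions, so the errors could grow when we compose them. We replace them by their polar parts.

\begin{lemma}\label{polar}
Let $T=U|T|$ be the polar decomposition of an operator between finite dimensional Hilbert spaces. If $T^*\zeta=\xi$, then $\|U\xi-\zeta\|\le2\|T\xi-\zeta\|$.
\end{lemma}
\begin{proof}
The selfadjoint operator $H=\left(\begin{smallmatrix}0&T^*\\T&0\end{smallmatrix}\right)$ has $\sgn H=\left(\begin{smallmatrix}0&U^*\\U&0\end{smallmatrix}\right)$. Since $|\sgn x-1|\le2|x-1|$ for all real $x$, the spectral theorem gives
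\[
\|U\xi-\zeta\|\le\|(\sgn H-1)(\xi\oplus\zeta)\|\le2\|(H-1)(\xi\oplus\zeta)\|=2\|T\xi-\zeta\|\,.\qedhere
\]
\end{proof}

\begin{theorem}\label{ext}
Let $\Theta:N\to N$ be a morphism of dimension $n$. There are at most $2n^{12\log_2n+36}$ isomorphism classes of irreducible extensions $\alpha$ of $N$ with $\bar\alpha\alpha\prec\Theta$.
\end{theorem}
\begin{proof}
Let $\alpha_1,\dots,\alpha_m$ be pairwise non-isomorphic such extensions. Let $U_g$ be the polar part of $T_g$ and put $g_0=\lceil3\log_2n\rceil+8$. By Proposition \ref{shift} and Lemma \ref{polar}, for $g>g_0$ and every $i$,
\[
\|U_{g-1}\cdots U_{g_0}\Psi_{g_0}^{\alpha_i}-\Psi_g^{\alpha_i}\|\le2n^{3/2}\sum_{h\ge g_0}2^{-h/2}<\frac12\,.
\]
Let $E_g$ be the projection onto the range of $U_{g-1}\cdots U_{g_0}$, and let $\xi_i=\Psi_g^{\alpha_i}/\|\Psi_g^{\alpha_i}\|$. As $\|\Psi_g^{\alpha_i}\|\ge1$, we have $\|E_g\xi_i\|^2\ge3/4$. If $\Gamma_g$ is the Gram matrix of the $\xi_i$, it follows that
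\[
\frac34\,m\le\sum_i\|E_g\xi_i\|^2\le\|\Gamma_g\|_{\rm op}\,{\rm rank}\,E_g\le\|\Gamma_g\|_{\rm op}\dim\HH_{g_0}\,.
\]
By Proposition \ref{overlap}, $\Gamma_g$ tends to the identity as $g\to\infty$. So $m\le\frac43n^{4g_0}$ by \eqref{dim}, and $g_0\le3\log_2n+9$.
\end{proof}

\section{The bound in the general case}

Put
\[
e(J,r)=2J^{12\log_2J+36}\,(2J^2)^{\min(r,\,J^{1/4})}\,.
\]
Note that $\log e(J,r)=O(J^{1/4}\log J)$ as $J\to\infty$, uniformly in $r$.

\begin{lemma}\label{small}
Let $\iota:N\to M$ be a morphism of dimension $\sqrt J$ with $r$ irreducible summands. Let $\E$ be the set of isomorphism classes of extensions $\alpha$ with $d(\alpha)\le J^{1/4}$ that occur in a factorization of $\iota$. Then $|\E|\le e(J,r)$.
\end{lemma}
\begin{proof}
Let $\beta\alpha\cong\iota$ and let $\alpha=\bigoplus_i\alpha_i$ be the irreducible decomposition. It has at most $\min(r,J^{1/4})$ terms. We have
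\[
\bar\alpha_1\alpha_i\prec\bar\alpha\alpha\prec\bar\alpha\bar\beta\beta\alpha\cong\bar\iota\iota\,.
\]
By Theorem \ref{ext} with $\Theta=\bar\iota\iota$, there are at most $2J^{12\log_2J+36}$ possibilities for the class of $\alpha_1$. Fix a representative $\alpha_1:N\to P$. Every other summand satisfies $\alpha_i\prec\alpha_1\bar\alpha_1\alpha_i\prec\alpha_1\bar\iota\iota$. This morphism has dimension at most $J^2$, so each summand is either absent or one of at most $J^2$ sectors.
\end{proof}

\begin{theorem}\label{main}
Let $N\subset M$ be an inclusion of factors with finite minimal index $J$, whose relative commutant has rank $r$. Then
\begin{equation}\label{bound}
\nu(N\subset M)\le\frac27\,7^{\sqrt{J/7}}+2e(J,r)\,8^{\sqrt{J/8}}=\Big(\frac27+o(1)\Big)7^{\sqrt{J/7}}\,,
\end{equation}
where $o(1)$ tends to zero as $J\to\infty$, uniformly over all inclusions. The term $\frac27\,7^{\sqrt{J/7}}$ in the inequality can be omitted unless there is an intermediate factor $P$ such that $N\subset P$ or $P\subset M$ has minimal index $7$. Moreover
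\begin{equation}\label{rank}
\nu(N\subset M)\le2e(J,r)\,J^{r/2}\,.
\end{equation}
\end{theorem}
\begin{proof}
By Lemma \ref{fact}, it suffices to count the classes of factorizations $(\alpha,\beta)$ of $\iota$. Put $D=\sqrt J=d(\alpha)d(\beta)$. One of the two dimensions is at most $J^{1/4}$. So we count the factorizations with $d(\alpha)\le J^{1/4}$, and then apply the same count to $\bar\iota$. This accounts for the factor $2$.

Choose a representative of each class in $\E$. By Lemma \ref{options}, $\ell_\alpha(\iota)\le J^{r/2}$, and Lemma \ref{small} gives \eqref{rank}.

By Proposition \ref{lifts}, each non-exceptional $\alpha\in\E$ contributes at most $\gamma_8^D$ classes. An exceptional $\alpha$ contributes at most
\[
\tfrac17\gamma_8^D\,x^{d_\alpha(\iota)}+1\,,\qquad x=\gamma_7/\gamma_8>1\,.
\]
An irreducible summand of $\iota$ is special for at most one class of extensions, so $\sum_\alpha d_\alpha(\iota)\le D$. The function $a\mapsto x^a-1$ is increasing and superadditive on $[0,\infty)$. Hence
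\[
\sum_\alpha(x^{d_\alpha(\iota)}-1)\le x^D-1\,.
\]
Since $\frac17\gamma_8^D+1\le\gamma_8^D$, the total number of classes with $d(\alpha)\le J^{1/4}$ is at most
\[
\tfrac17\gamma_7^D+|\E|\,\gamma_8^D\,.
\]
This gives the inequality in \eqref{bound}. Its second term is negligible because $\gamma_8<\gamma_7$ and $\log e(J,r)=o(D)$.

Finally, an exceptional extension has index $7$. If no intermediate factor has minimal index $7$ at either end, only non-exceptional extensions have to be counted.
\end{proof}

\section{The optimal bound}\label{optimal}

We now construct inclusions that attain \eqref{bound} asymptotically. Let $\mathcal R$ be the hyperfinite II$_1$ factor, with an outer action of $\ZZ_q\times\ZZ_m$. Let $\kappa$ be a generator of $\ZZ_q$, and let $h_1,\dots,h_m$ be the elements of $\ZZ_m$. Denote by $\mathcal R^\kappa$ the fixed point algebra and put
\[
M=M_m(\mathcal R)\,,\qquad N=\{\diag(h_1(x),\dots,h_m(x)):x\in\mathcal R^\kappa\}\,.
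\]
The inclusion $\mathcal R^\kappa\subset\mathcal R$ is irreducible with index $q$, and $L^2(\mathcal R)\otimes_{\mathcal R^\kappa}L^2(\mathcal R)$ is the sum of the bimodules given by the powers of $\kappa$. By Frobenius reciprocity, the maps $h_i|_{\mathcal R^\kappa}$ into $\mathcal R$ are irreducible and pairwise inequivalent. So $N'\cap M=\CC^m$ consists of the scalar diagonal matrices. By the local index formula \cite{Jo} and the additivity of the dimension, both the Jones index and the minimal index of $N\subset M$ equal $qm^2$.

\begin{proposition}\label{example}
For this inclusion $\nu(N\subset M)\ge q^{m-1}$. If $q\ne m^2$, then $\nu(N\subset M)\ge2q^{m-1}$.
\end{proposition}
\begin{proof}
For $a\in\ZZ_q^m$ with $a_1=0$, put
\[
P_a=\{\diag(h_1\kappa^{a_1}(x),\dots,h_m\kappa^{a_m}(x)):x\in\mathcal R\}\,.
\]
This is an intermediate factor with $[P_a:N]=q$. The first diagonal entry of an element of $P_a$ determines the others, so $P_a$ determines $a$. As $P_a$ commutes with $N'\cap M$, these $q^{m-1}$ factors are pairwise non-conjugate.

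Next let $\omega=e^{2\pi i/q}$, and let $Q_a$ be the fixed point algebra of the automorphism
\[
(x_{ij})\mapsto(\omega^{a_i-a_j}\kappa(x_{ij}))
\]
of $M$. This automorphism generates an outer action of $\ZZ_q$, so $Q_a$ is a factor with $[M:Q_a]=q$. It contains $N$, since each $h_i$ commutes with $\kappa$. The $(i,1)$ entries of its elements fill the nonzero eigenspace of $\kappa$ with eigenvalue $\omega^{-a_i}$, so $Q_a$ determines $a$. As $Q_a$ contains $N'\cap M$, these $q^{m-1}$ factors are pairwise non-conjugate too.

Finally $[Q_a:N]=m^2$, so the two families are disjoint if $q\ne m^2$.
\end{proof}

\begin{corollary}\label{sharp}
Let $\nu(J)$ be the maximum of $\nu(N\subset M)$ over all inclusions of factors with index at most $J$. For $J\ge7$,
\[
2\cdot7^{\lfloor\sqrt{J/7}\rfloor-1}\le\nu(J)\le(2+o(1))\,7^{\sqrt{J/7}-1}\,.
\]
In particular $\nu(7m^2)\sim2\cdot7^{m-1}$ as $m\to\infty$, and \eqref{intro} holds.
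\end{corollary}
\begin{proof}
Combine Theorem \ref{main} with Proposition \ref{example} for $q=7$.
\end{proof}

The bound \eqref{rank} reads $\log\nu=O(r\log J+\log^2J)$, and neither term can be dropped. Proposition \ref{example} with $m=r$ and $q\ge r^2$ gives $\nu\ge J^{(r-1)/2}$. The crossed product by an outer action of $\ZZ_2^p$ has $r=1$, $J=2^p$ and at least $2^{\lfloor p^2/4\rfloor}$ intermediate subfactors.

\section{Further comments}

One may also count the intermediate von Neumann algebras with arbitrary center. Let $\nu^*(J)$ be the maximal number of their conjugacy classes, over inclusions of factors with index at most $J$. Let $B_m$ be the Bell number, the number of partitions of a set with $m$ elements.

\begin{corollary}
There is an absolute constant $C$ such that, with $m=\lfloor\sqrt J\rfloor$,
\[
B_m\le\nu^*(J)\le C^mB_m\,.
\]
Consequently
\[
\log\nu^*(J)=\tfrac12\sqrt J\log J-\sqrt J\log\log J+O(\sqrt J)\,.
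\]
\end{corollary}
\begin{proof}
Let $P$ be an intermediate von Neumann algebra. Its center is contained in $N'\cap M$. After a conjugation, it lies in a fixed maximal abelian subalgebra $\CC^r$, where $r\le m$. So there are at most $B_m$ possibilities for the minimal central projections $p_i$ of $P$.

Each $Pp_i$ is an intermediate factor of $Np_i\subset p_iMp_i$. These inclusions have dimensions $D_i$ with $\sum_iD_i\le\sqrt J$. By Theorem \ref{main}, there is an absolute constant $C_0\ge1$ such that $Pp_i$ falls in one of at most $C_0\gamma_7^{D_i}$ classes. Conjugating unitaries in the corners add up to a unitary of $N'\cap M$. Therefore $\nu^*(J)\le B_mC_0^m\gamma_7^{\sqrt J}$.

For the lower bound, take $q=1$ in Section \ref{optimal}. Every partition of $\{1,\dots,m\}$ gives an intermediate algebra of block diagonal matrices. These algebras contain $N'\cap M$, so they are pairwise non-conjugate. The last formula follows from $\log B_m=m\log m-m\log\log m+O(m)$ \cite{dB}.
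\end{proof}

The ratio $\gamma_7/\gamma_8$ is about $1.0003$, so the first term in \eqref{bound} dominates only for very large index. This slow convergence reflects actual examples, since Proposition \ref{example} with $q=8$ gives $\frac14\,8^{\sqrt{J/8}}$ classes at $J=8m^2$. We have not determined the exact value of $\nu(J)$ for a given $J$, nor have we tried to optimize the numerical constants in Theorem \ref{ext}.

\end{document}
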